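\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,fullpage}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\br}{\mathbf{r}}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\dd}{\,\mathrm{d}}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{df}[lem]{Definition}
\newtheorem{proposition}[lem]{Proposition}
\newtheorem*{rem*}{Remark}

\title{\bf On local limit theorems for the discrepancy of random toral translations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kesten (for intervals) and Dolgopyat and Fayad (for random boxes in dimension $d\ge2$) proved that the discrepancy of $(x+n\alpha)_{n<N}$, with $\alpha,x\in\T^d$ chosen at random, is asymptotically Cauchy distributed at the scale $(\log N)^d$. Dolgopyat and Fayad asked whether a local limit theorem holds. We prove that it does, in both settings and in every dimension. The main step is a bound for the characteristic function of the number of visits to a fixed parallelepiped, valid at all frequencies.
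\end{abstract}

\section{Introduction and main results}

Let $d\ge1$ and let $V\in GL_d(\R)$ have columns $v_1,\dots,v_d$. For $\alpha,x\in\T^d=\R^d/\Z^d$, the Birkhoff sum
\[
Z_N=\#\{(n,m)\in\Z\times\Z^d:\ 0\le n<N,\ x+n\alpha+m\in V[0,1)^d\}
\]
counts the visits of an orbit of the translation by $\alpha$ to the parallelepiped spanned by the $v_i$. Its discrepancy is $D_N=Z_N-N|\det V|$. Throughout, $\alpha$ and $x$ are independent and uniformly distributed, so translating the parallelepiped has no effect on the law of $D_N$.

\begin{df}[Proper parallelepipeds]
The matrix $V$ is \emph{proper} if the $2^d$ vertices of $V[0,1]^d$ are distinct modulo $\Z^d$.
\end{df}

This is an open condition, and it holds for every box with sides parallel to the axes and shorter than $1$. By a \emph{random box} we mean $V=M\operatorname{diag}(l_1,\dots,l_d)$, where each $l_i$ is uniform on a non-degenerate closed subinterval of $(0,1)$, and $M$ is Haar distributed among the matrices in $SL_d(\R)$ whose entries differ from those of the identity by less than $\varepsilon_0$. All these variables are independent of each other and of $(\alpha,x)$. We take $\varepsilon_0$ so small that $V$ stays in a compact set of proper matrices.

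Write $\mathfrak c(y)=1/(\pi(1+y^2))$ for the standard Cauchy density. The global behaviour of $D_N$ is given by the following results from \cite{K1,K2} and \cite{DF2}; see also \cite[Section 3]{DF}.

\medskip
\noindent{\bf Theorem A.} (Kesten, 1960, 1962). {\it Let $d=1$ and $V=l\in(0,1)$. There is $c(l)>0$ such that $D_N/(c(l)\log N)$ converges in distribution to the standard Cauchy law.}

\medskip
\noindent{\bf Theorem B.} (Dolgopyat, Fayad, 2020). {\it Let $d\ge2$ and let $V$ be a random box. There is $c_d>0$ such that $D_N/(c_d(\log N)^d)$ converges in distribution to the standard Cauchy law.}

\medskip
These theorems do not determine the size of the probability that $D_N$ falls into a bounded interval. At the end of \cite[Section 3]{DF}, Dolgopyat and Fayad ask whether the limit laws for the discrepancy have local versions, that is, whether $a_N\PP[D_N\in J]\to c|J|$ for bounded intervals $J$, where $a_N$ is the normalization in the limit law.

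The closest local results concern the circle and special rotation numbers. The visits to zero of the ``deterministic random walk'' $2Z_n-n$, with $l=1/2$, were studied for quadratic $\alpha$ in \cite{AK,ADDS} and for badly approximable $\alpha$ in \cite{ABN}. For random $\alpha$ we know of no earlier local limit theorem, even for $d=1$. We answer the question for intervals and for boxes.

\begin{thm}\label{T1}
Let $d=1$, $V=l\in(0,1)$ and $a_N=c(l)\log N$. Then
\[
\lim_{N\to\infty}\ \sup_{m\in\Z}\left|a_N\,\PP[Z_N=m]-\mathfrak c\Big(\frac{m-Nl}{a_N}\Big)\right|=0.
\]
\end{thm}

\begin{thm}\label{T2}
Let $d\ge2$, let $V$ be a random box and let $a_N=c_d(\log N)^d$. For every bounded interval $J$,
\[
\lim_{N\to\infty}\ \sup_{z\in\R}\left|a_N\,\PP[D_N\in z+J]-|J|\,\mathfrak c\Big(\frac z{a_N}\Big)\right|=0.
\]
In particular, $a_N\PP[D_N\in J]\to|J|/\pi$.
\end{thm}

Both follow from an estimate in which the parallelepiped is fixed and subject to no Diophantine condition.

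\begin{thm}\label{T3}
Let $d\ge1$, $B>0$, and let $\mathcal V$ be a compact set of proper matrices. Uniformly for $V\in\mathcal V$, $N\ge2$ and $|t|\le\pi$,
\[
\int_{\T^d}\left|\int_{\T^d}e^{itZ_N}\dd x\right|\mathrm d\alpha\ \ll_{\mathcal V,B}\ \big(1+|t|(\log N)^d\big)^{-B}.
\]
\end{thm}

\begin{rem*}
By Fourier inversion, Theorem \ref{T3} gives $\max_m\PP[Z_N=m]\ll(\log N)^{-d}$ for every proper $V$. Theorem \ref{T1} shows that the deterministic random walk has on average $(1+o(1))N/(2\pi c(\frac12)\log N)$ zeros up to time $N$. The question in \cite{DF} is also posed for other sets, notably strictly convex bodies, for which $a_N$ is a power of $N$. We do not treat those sets.
\end{rem*}

The starting point of the proof is an idea of Fr\"uhwirth and Hauke \cite{FH}, who used it to rule out temporal limit theorems on the circle. They restrict the denominators $q$ to a set of positive density on which multiplication by $q$ keeps the discontinuities apart, and they find unusually good approximations to $\alpha$ within that set. Such an approximation forces the Birkhoff sums to oscillate \emph{for every starting point}. We carry this over to $\T^d$, with approximations whose quality is tuned to $1/|t|$. That resonances of this kind govern the discrepancy of boxes is known from \cite{Beck,DF2}.

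One resonance yields only a little cancellation in $\int e^{itZ_N}\dd x$. The new ingredient is an inequality (Lemma \ref{two}) showing that the gains from different resonances multiply, and this is where uniformity in the starting point is needed. The inequality uses Gowers' box norms. As in Roth's method \cite{Roth}, it compares boxes of equal volume and different shapes.

Section \ref{pre} collects notation and classical tools. In Section \ref{prep} we prove the multiplicative inequality and find the scales at which cancellation occurs. In Section \ref{main} we combine these scales along a binary tree and deduce the three theorems.

\section{Prerequisites}\label{pre}

\subsection*{Notation}
We write $e(y)=e^{2\pi iy}$, and $\|y\|$ is the distance from $y$ to $\Z$. Constants in $O$, $\ll$, $\gg$ and $\asymp$, and the meaning of ``small'' and ``large'', may depend on $d$, $\mathcal V$ and $B$ only, unless we say otherwise. For a vector $\bb$ of non-negative integers, $|\bb|$ is the sum of its entries.

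A \emph{shape} is a vector $\br=(r_0,\dots,r_d)$ of integer powers of $2$, and its \emph{volume} is $r_0\cdots r_d$. Shapes are ordered coordinatewise. A \emph{cell} of shape $\br$ is any translate of $\prod_i[0,r_i)\subset\R^{d+1}$. We use oriented intervals: $\one_{[a,b)}=\one_{[a,\infty)}-\one_{[b,\infty)}$ for all real $a,b$. For a locally finite signed measure $\sigma$ on $\R^{d+1}$ we put
\[
\sigma[y,y')=\int\prod_{i=0}^d\one_{[y_i,y_i')}(z_i)\dd\sigma(z),
\]
and we understand other products of oriented intervals in the same way.

\subsection*{Box norms}
Let $X=X_1\times\dots\times X_k$ be a product of probability spaces, and let $y^0,y^1\in X$ be independent. For $\epsilon\in\{0,1\}^k$ put $y^\epsilon=(y_i^{\epsilon_i})_i$. With $\mathcal C$ denoting complex conjugation, the box norm of a bounded function $f$ is defined by
\[
\|f\|_{\square(X)}^{2^k}=\E\prod_\epsilon\mathcal C^{|\epsilon|}f(y^\epsilon).
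\]
Applying the Cauchy--Schwarz inequality once in each coordinate gives the Gowers--Cauchy--Schwarz inequality (see \cite[Appendix B]{GT})
\begin{equation}\label{gcs}
\Big|\E\prod_\epsilon\mathcal C^{|\epsilon|}f_\epsilon(y^\epsilon)\Big|\le\prod_\epsilon\|f_\epsilon\|_{\square(X)}.
\end{equation}
In particular, $|\E f|\le\|f\|_{\square(X)}$.

\subsection*{Lattices and continued fractions}
We use two consequences of the theorems of Minkowski and Mahler on successive minima \cite[Chapter VIII]{Cas}. Let $\Lambda\subset\R^{d+1}$ be a lattice.
\begin{itemize}
\item If $\Lambda$ has covolume $O(1)$ and no non-zero vector shorter than $\rho$, then it has a fundamental domain of diameter $O(\rho^{-d})$.
\item If the dual lattice has no non-zero vector shorter than $\eta$, then $\Lambda$ has a fundamental domain of diameter $O(1/\eta)$.
\end{itemize}
The convergents $p_j/q_j$ of $\alpha=[0;a_1,a_2,\dots]$ satisfy
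\[
q_{j+1}=a_{j+1}q_j+q_{j-1},\qquad p_jq_{j-1}-p_{j-1}q_j=\pm1,\qquad |q_j\alpha-p_j|<1/q_{j+1}.
\]
The numbers with given $a_1,\dots,a_j$ form an interval of length at most $q_j^{-2}$, in which the event $a_{j+1}=a$ has relative measure $\asymp a^{-2}$; see \cite{Kh}.

\section{Proof of Theorems \ref{T1}--\ref{T3}}

\subsection{Preparatory Lemmas}\label{prep}

Fix $V\in\mathcal V$ and $0<|t|\le\pi$. Besides $\alpha$ we use a second parameter $\beta\in\T^d$, which will eventually be $-N\alpha$. Put $v_0=\beta$ and $v_S=\sum_{i\in S}v_i$ for $S\subseteq\{0,\dots,d\}$. For $n\in\Z$ and $m\in\Z^d$, define the \emph{atoms} and the signed measure
\[
z(n,m,S)=\big(n,\,V^{-1}(n\alpha+m-v_S)\big),\qquad \sigma=\sum_{n,m,S}(-1)^{|S|}\delta_{z(n,m,S)}.
\]
Atoms are counted by their labels $(n,m,S)$. Those with $S=\emptyset$ form a lattice $\Lambda$ of covolume $1/|\det V|$, and $\sigma$ is $\Lambda$-periodic. The dual lattice consists of the vectors
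\[
\xi(p,k)=(p-k\cdot\alpha,\ k\cdot v_1,\dots,k\cdot v_d),\qquad p\in\Z,\ k\in\Z^d.
\]
For a cell $Q$, let $y,y'$ be independent and uniform in $Q$, and set
\[
U(Q)=\E\,e^{it\sigma[y,y')},\qquad U(\br)=\sup\{U(Q):Q\text{ has shape }\br\}.
\]

\begin{proposition}\label{basic}
We have $U(Q)\in[0,1]$ for every cell $Q$. Moreover:
\begin{itemize}
\item[(i)] If $\bs\le\br$, then $U(\br)\le U(\bs)$.
\item[(ii)] If $\beta=-N\alpha$, then $|\int e^{itZ_N}\dd x|\le U(\br)^{1/2^{d+1}}$ for every shape $\br$.
\item[(iii)] Let $r_0\ge1\ge r_1=\dots=r_d$. Moving $(\alpha,\beta)$ by at most $\delta$ changes $U(\br)$ by $O(\delta r_0^2/r_1)$.
\end{itemize}
\end{proposition}

\begin{proof}
Write $Q=I\times Q'$ with $I\subset\R$. For $u\in I$ and $W=(w,w')\in Q'\times Q'$ let
\[
F(u,W)=\exp\big(it\,\sigma([0,u)\times[w,w'))\big).
\]
Then
\begin{equation}\label{square}
U(Q)=\E_W|\E_uF(u,W)|^2\in[0,1].
\end{equation}
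By convexity, $U(Q)$ is at most the mean of $U$ over the two cells obtained by halving $I$. The same holds in every coordinate, which proves (i).

For (ii), let $Z(y)$ be the number of points of $\Lambda$ in $y+[0,N)\times[0,1)^d$. The points $y=(-\tau,-V^{-1}x)$ with $\tau\in[0,1)$ and $x\in[0,1)^d$ form a fundamental domain of $\Lambda$, on which $Z(y)=Z_N$. Hence $\int e^{itZ_N}\dd x$ is the mean of $e^{itZ}$ over $\R^{d+1}/\Lambda$, and so it is an average of means of $e^{itZ}$ over cells of shape $\br$. Apply the identity
\[
\one_{[a,a+h)}-\one_{[b,b+h)}=\one_{[a,b)}-\one_{[a+h,b+h)}
\]
in each coordinate. Since $\Lambda-(N,0)=\Lambda-(0,V^{-1}\beta)$, we obtain $\sum_\epsilon(-1)^{|\epsilon|}Z(y^\epsilon)=\sigma[y^0,y^1)$. Thus $U(Q)=\|e^{itZ}\|_{\square(Q)}^{2^{d+1}}$, and (ii) follows from \eqref{gcs}.

For (iii), periodicity allows us to consider only cells for which $I$ starts in $[0,1)$. Then $O(r_0)$ atoms lie in $Q$ before or after the perturbation. Each keeps its zeroth coordinate and moves by $O(\delta r_0)$. The value $\sigma[y,y')$ changes only if some $y_i$ or $y_i'$ lies between the old and the new $i$th coordinate of one of these atoms. This has probability $O(\delta r_0^2/r_1)$.
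\end{proof}

\begin{lem}\label{two}
Let $\br$ be a shape, let $H\ge1$ be a power of $2$, and put
\[
\br'=(r_0,r_1/H,\dots,r_d/H),\qquad \br''=(r_0/H^d,r_1,\dots,r_d).
\]
If every cell of shape $\br''$ contains at most $K$ atoms, then
\[
U(\br)\le U(\br')^{1/2}\,U(\br'')+8dK/H.
\]
\end{lem}

\begin{proof}
Let $Q=I\times Q'$ have shape $\br$, and let $F,u,W$ be as in \eqref{square}. Cut $I$ into $H^d$ equal pieces and each side of $Q'$ into $H$ equal pieces. Obtain $u^*$ and $W^*$ by resampling $u$ and each of the $2d$ coordinates of $W$, independently and uniformly within its piece. We have
\begin{equation}\label{swap}
F(u,W)=F(u^*,W)\,\overline{F(u^*,W^*)}\,F(u,W^*)
\end{equation}
unless replacing $W$ by $W^*$ changes $\sigma([u^*,u)\times[w,w'))$. Let $I'$ be the piece containing $u$. A change can occur only if, for one of the at most $K$ atoms in $I'\times Q'$ and some $i\ge1$, the $i$th coordinate of the atom shares its piece with $w_i$ or $w_i'$. So \eqref{swap} fails with probability at most $2dK/H$.

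Define
\[
h(u^*,W^*)=\overline{F(u^*,W^*)}\ \E[F(u,W^*)\mid u^*,W^*],\qquad b(W,W^*)=\E_{u^*}\big[F(u^*,W)\,h(u^*,W^*)\big].
\]
Then $|b|\le1$ and $\E\,|\E_uF(u,W)-b|\le4dK/H$, whence
\begin{equation}\label{Ub}
U(Q)\le\E|b|^2+8dK/H.
\end{equation}
By \eqref{square}, $\E|h|^2$ is the mean of $U(I'\times Q')$ over the pieces $I'$, so $\E|h|^2\le U(\br'')$.

Now condition on $W^*$. The variables $w_i$ and $w_i'$ are then independent and uniform on certain pieces $J_i^0$ and $J_i^1$. Let $u_1,u_2$ be independent and uniform in $I$, and put
\[
\Gamma(u_1,u_2)=\E\big[F(u_1,W)\overline{F(u_2,W)}\mid u_1,u_2,W^*\big].
\]
Expanding the square and using the Cauchy--Schwarz inequality in $(u_1,u_2)$, we get
\begin{equation}\label{HS}
\E\big[|b|^2\mid W^*\big]\le\big(\E_{u_1,u_2}|\Gamma|^2\big)^{1/2}\ \E_{u^*}|h(u^*,W^*)|^2.
\end{equation}
Let $f(w)=\exp(it\sigma([u_2,u_1)\times[0,w)))$. The function $F(u_1,W)\overline{F(u_2,W)}$ is the product of the values of $f$ at the $2^d$ vertices of $[w,w')$, conjugated according to parity. The vertex with label $\epsilon\in\{0,1\}^d$ ranges over $J^\epsilon=\prod_iJ_i^{\epsilon_i}$. Identify these boxes by translation. Then \eqref{gcs} and the inequality of arithmetic and geometric means give
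\[
|\Gamma|^2\le|\Gamma|\le\prod_\epsilon\|f\|_{\square(J^\epsilon)}\le2^{-d}\sum_\epsilon\|f\|_{\square(J^\epsilon)}^{2^d}.
\]
Finally, $\E_{u_1,u_2}\|f\|_{\square(J^\epsilon)}^{2^d}=U(I\times J^\epsilon)\le U(\br')$, whatever $W^*$ is. Inserting this into \eqref{HS} and \eqref{Ub} proves the lemma.
\end{proof}

The next statement is a multidimensional form of the choice of denominators in \cite{FH}.

\begin{proposition}\label{dens}
Let $d\ge2$. There is $\eta\in(0,\frac12]$ with the following property. For large $L$ and $\bb\in\Z^d\cap[L,3L]^d$, let $\mathcal B_\bb$ be the set of $k\in\Z^d$ with $|k\cdot v_i|\le2^{b_i}$ for $1\le i\le d$. Let $\mathcal K_\bb$ be the set of primitive $k\in\mathcal B_\bb$ with
\[
k\cdot v_1>0,\qquad |k\cdot v_i|>\eta2^{b_i},\qquad\|k\cdot v_i\|\ge\eta\qquad(1\le i\le d).
\]
Then $\#\mathcal K_\bb\asymp\#\mathcal B_\bb\asymp2^{|\bb|}$.
\end{proposition}

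\begin{proof}
The points $(k\cdot v_i)_{1\le i\le d}$ form a lattice from a compact family. An axis-parallel box with sides $h_i$ therefore contains $O(\prod(1+h_i))$ of them, and $\gg\prod h_i$ of them if all $h_i$ are large. It remains to bound $\#\mathcal K_\bb$ from below.

As $V$ is proper, the measure $\sum_{S\subseteq\{1,\dots,d\}}(-1)^{|S|}\delta_{v_S}$ on $\T^d$ is non-zero. So one of its Fourier coefficients $\prod_{i\ge1}(1-e(k^0\cdot v_i))$ is non-zero. By compactness, we may assume that $k^0=O(1)$ and $\|k^0\cdot v_i\|\ge2\eta_0$ for $i\ge1$, with $\eta_0\gg1$.

By the pigeonhole principle, there are $\gg2^{|\bb|}$ vectors $k$ with $|k\cdot v_i|\le2^{b_i}/4$ whose images $(k\cdot v_i)_i\bmod\Z^d$ lie in one cube of side $\eta_0$. Subtract one of them from all of them and add $k^0$. This gives $\gg2^{|\bb|}$ vectors $k\in\mathcal B_\bb$ with $\|k\cdot v_i\|\ge\eta_0$ for all $i\ge1$.

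A non-zero vector in $\mathcal B_\bb$ can be divisible by $g$ only if $g\ll\max_i2^{b_i}$, and then there are $O(2^{|\bb|}g^{-1}(g^{-1}+2^{-L}))$ such vectors. Thus only $O(2^{|\bb|}(G^{-1}+L2^{-L}))$ vectors have greatest common divisor larger than $G$. Discard them, with $G$ a large constant. Divide each remaining vector by its greatest common divisor and adjust its sign. This map is at most $2G$-to-one, and its values satisfy $\|k\cdot v_i\|\ge\eta_0/G$. Lastly, only $O((\eta+2^{-L})2^{|\bb|})$ vectors have $|k\cdot v_i|\le\eta2^{b_i}$ for some $i$, so a small $\eta$ works.
\end{proof}

For $d=1$ we put $\eta=\frac12$. From now on $\rho>0$ is a small parameter, and $R$ and $A$ are the powers of $2$ determined by
\[
\rho^{-d-4}\le R<2\rho^{-d-4},\qquad1\le A|t|R^{d+2}<2.
\]
We give two sufficient conditions for cancellation: an isolated atom when $t$ is not too small, and a resonance otherwise.

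\begin{lem}\label{gate}
Let $\bs$ be a shape and put $|\xi|_\bs=\max_i|\xi_i|s_i$. Each of the following conditions implies $U(R\bs)\le1-R^{-6d-11}$.
\begin{itemize}
\item[(a)] We have $|t|\ge R^{-d-3}$, the volume of $\bs$ is $1$, and $z(0,0,\emptyset)$ is the only atom in $\prod_i[-\rho s_i,\rho s_i]$.
\item[(b)] The volume of $\bs$ is $A$, every non-zero dual vector satisfies $|\xi|_\bs\ge\eta$, and there is $(p,k)$ with $|\xi(p,k)|_\bs\le1$ and $\prod_{i=0}^d\|k\cdot v_i\|\ge\rho^4$.
\end{itemize}
\end{lem}

\begin{proof}
Rescale the coordinates so that $\bs$ becomes $(1,\dots,1)$, and let $Q$ be any cube of side $R$. We use
\[
1-U(Q)=\E\big[1-\cos(t\sigma[y,y'))\big],\qquad 1-\cos u\ge u^2/5\quad(|u|\le\pi).
\]

In case (a), $\Lambda$ has a fundamental domain of diameter $O(\rho^{-d})$. Hence $Q$ contains $z+[-\rho,\rho]^{d+1}$ for some $z\in\Lambda$, and by periodicity $z$ is the only atom in this small cube. So $\sigma[y,y')=1$ with probability at least $(\rho/R)^{2d+2}$. Thus $1-U(Q)\gg t^2R^{-4d-4}\ge R^{-6d-10}$.

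In case (b), $\Lambda$ has density $A|\det V|$ and a fundamental domain of diameter $O(1)$. Hence $Q$ contains $O(AR^{d+1})$ atoms, and $|t\sigma[y,y')|\le\pi$ always. Let $\psi$ be a fixed smooth bump function of integral $1$ supported inside the unit cube, transported to $Q$ by a translation and a dilation. Put $\phi(z)=e(\xi(p,k)\cdot z)\psi(z)$. On the atoms with label $S$ the exponential equals $e(-k\cdot v_S)$, and the sum of $\psi$ over these atoms is the Riemann sum $A|\det V|R^{d+1}(1+O(1/R))$. Since $1/R\le\rho^5$,
\[
\Big|\int\phi\dd\sigma\Big|=A|\det V|R^{d+1}\,\Big|\prod_{i=0}^d\big(1-e(-k\cdot v_i)\big)+O(1/R)\Big|\gg AR^{d+1}\rho^4.
\]
On the other hand, for every $y\in Q$, integrating in each variable gives
\[
\int\phi\dd\sigma=(-1)^{d+1}\int_Q\partial_0\cdots\partial_d\phi(y')\ \sigma[y,y')\dd y',
\]
and the derivative is $O(1)$. Therefore $\E|\sigma[y,y')|\gg A\rho^4$, and $1-U(Q)\gg(tA\rho^4)^2\ge R^{-2d-6}$. As $R$ is large, the lemma follows.
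\end{proof}

We next show that these conditions are likely to hold, even if $(\alpha,\beta)$ is confined to a small cube. Let $L$ be a large multiple of $8d$, and put
\[
P=2^{L/(8d)},\qquad\br_L=(2^{(d+1)L},2^{-L},\dots,2^{-L}).
\]
The shape $\br_L$ has volume $2^L$. Let $\Omega\subset\T^{2d}$ be any axis-parallel cube of side $1/P$, and let $\PP_\Omega$ be the uniform distribution of $(\alpha,\beta)$ on $\Omega$. Let $\nu$ be the probability measure whose density is the product of $2d$ Fej\'er kernels $P^{-1}(\sin\pi Py/\sin\pi y)^2$, translated to the centre of $\Omega$. Then $\PP_\Omega\le O(1)\,\nu$. The density of $\nu$ is at most $P^{2d}$, and its Fourier coefficients vanish outside $(-P,P)^{2d}$. Under $\nu$, the variables $\alpha$ and $\beta$ are independent.

\begin{proposition}\label{first}
Let $h_0>0$ and $0<h_1,\dots,h_d\le2^{-L}$. Under $\PP_\Omega$, the expected number of atoms other than $z(0,0,\emptyset)$ in $\prod_i[-h_i,h_i]$ is $O(h_0\cdots h_d+2^{-L/2})$.
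\end{proposition}

\begin{proof}
We may work with $\nu$. If $|n|\ge P$, then $n\alpha-v_S$ is uniform on $\T^d$, so these $n$ contribute $O(h_0\cdots h_d)$. If $0<|n|<P$, or if $n=0$ and $0\in S$, then $n\alpha-v_S$ is uniform when $(\alpha,\beta)$ is Haar distributed. These terms contribute $O(P^{2d+1}2^{-dL})=O(2^{-L/2})$. The remaining atoms are at distance $\gg1$ from the origin, because $V$ is proper.
\end{proof}

\begin{lem}\label{leaf}
Let $\br\le\br_L$ have volume $2^\ell$, where $\ell\ge\sqrt L/4$ and $|t|\ell^d\ge\rho^{-2}$. Then
\[
\PP_\Omega\big[U(\br)>1-R^{-6d-11}\big]\ll\rho.
\]
\end{lem}

\begin{proof}
Since $\ell\le L$, the numbers $1/\rho$, $R$ and $A\le1/|t|$ are bounded by a fixed power of $L$. In particular $2^{-L/2}\ll\rho$. Consider the $\bb\in\Z^d$ with
\begin{equation}\label{range}
2^{\ell/(4d)}\le r_i2^{b_i}\le2^{\ell/(2d)}\qquad(1\le i\le d).
\end{equation}
They lie in $[L,3L]^d$. For $a\in\{1,A\}$, the shape $\bs(\bb,a)=(a2^{|\bb|},2^{-b_1},\dots,2^{-b_d})$ has volume $a$. It satisfies $s_0\le a2^{-\ell/2}r_0$ and $s_i\le2^{-\ell/(4d)}r_i$ for $i\ge1$. Hence $R\bs(\bb,a)\le\br$, and this remains true if $\bb$ is changed by $O(\log L)$. By Proposition \ref{basic}(i), it suffices to show that with probability $1-O(\rho)$, Lemma \ref{gate} applies to one of these shapes.

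If $|t|\ge R^{-d-3}$, fix one $\bb$ as in \eqref{range}. By Proposition \ref{first}, condition (a) fails for $\bs(\bb,1)$ with probability $O(\rho)$. From now on let $|t|<R^{-d-3}$. Then
\begin{equation}\label{Asize}
A>R\ge1/\rho,\qquad\ell^d/A\ge\rho^{-2},
\end{equation}
and we verify condition (b).

\smallskip
\emph{The case $d\ge2$.} We work with $\nu$. Fix an integer $g$ with $2^{-g}\le\eta$, and use only those $\bb$ in \eqref{range} that lie in $g\Z^d$. There are $\gg\ell^d$ of them. The sets $\mathcal K_\bb$ are then disjoint, and any two vectors in their union are linearly independent. For $0\ne k\in\mathcal B_\bb$ let
\[
E_\bb(k)=\{\|k\cdot\alpha\|\le2^{-|\bb|}/A\}.
\]
This event has Haar measure $\mu_\bb=2^{1-|\bb|}/A$.

Let $k\in\mathcal K_\bb$. Some entry of $k$ has modulus at least $P$, so $k\cdot\alpha$ and $k\cdot\beta$ are independent and uniform under $\nu$. Let $k'\in\mathcal B_{\bb'}$ be linearly independent of $k$. Under Haar measure, $(k\cdot\alpha,k'\cdot\alpha)$ is uniform on $\T^2$. The same holds under $\nu$ unless a non-trivial integer combination of $k$ and $k'$ lies in $(-P,P)^d$. In that case $k'$ is within $O(P)$ of the line $\R k$, which leaves $O(P^d\max_i2^{b_i'})=O(P^d2^{|\bb'|-L})$ possibilities for $k'$. For those we use the bound $P^{2d}$ on the density. Thus, for any set $\mathcal A\subseteq\mathcal B_{\bb'}$ of vectors linearly independent of $k$,
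\begin{equation}\label{pairs}
\sum_{k'\in\mathcal A}\nu\big(E_\bb(k)\cap E_{\bb'}(k')\big)\le\mu_\bb\mu_{\bb'}\big(\#\mathcal A+O(2^{|\bb'|-L/2})\big).
\end{equation}

Let $X$ count the pairs $(\bb,k)$ with $k\in\mathcal K_\bb$ for which $E_\bb(k)$ occurs. By Proposition \ref{dens} and \eqref{Asize}, its mean $\Psi$ satisfies $\Psi\gg\ell^d/A\ge\rho^{-2}$. By \eqref{pairs}, its variance is at most $\Psi+O(2^{-L/2}\Psi^2)$. Hence $X\ge\Psi/2$ with probability $1-O(\rho)$.

Call a pair counted by $X$ \emph{spoiled} if $\|k\cdot\beta\|<\rho$, or if $E_\bb(k')$ occurs for some $k'\in\mathcal B_\bb$ linearly independent of $k$. By \eqref{pairs}, the mean number of spoiled pairs is $O((\rho+1/A)\Psi)=O(\rho\Psi)$. By Markov's inequality, an unspoiled pair $(\bb,k)$ exists with probability $1-O(\rho)$.

For such a pair, put $\bs=\bs(\bb,A)$. Then $|\xi(p,k)|_\bs\le1$ for a suitable $p$, and $\prod_{i=0}^d\|k\cdot v_i\|\ge\rho\eta^d\ge\rho^4$. If $|\xi(p',k')|_\bs<\eta$, then $k'$ is an integer multiple of the primitive vector $k$, since the pair is unspoiled. As $|k'\cdot v_1|<|k\cdot v_1|$, we get $k'=0$ and then $p'=0$. So (b) holds.

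\smallskip
\emph{The case $d=1$.} Write $v=v_1$. Call an index $j$ \emph{active} if
\[
\max(\|q_jv\|,\|q_{j-1}v\|)\ge\rho^2/2.
\]
Let $b$ satisfy \eqref{range}. By Proposition \ref{first}, with probability $1-O(\rho)$ we have
\begin{equation}\label{Gb}
\|n\alpha\|>\rho2^{-b}\quad(0<|n|\le\rho2^b),\qquad\|n\alpha-v\|>\rho2^{-b}\quad(|n|\le\rho2^b).
\end{equation}
Assume \eqref{Gb}, and let $j$ be minimal with $q_j>\rho2^b$. Taking $n=q_{j-1}$ shows that $q_j<2^b/\rho$.

We claim that $j$ is active. Otherwise $q_jv\equiv\varepsilon$ and $q_{j-1}v\equiv\varepsilon'\pmod1$ with $|\varepsilon|,|\varepsilon'|<\rho^2/2$. Then $n=q_j\varepsilon'-q_{j-1}\varepsilon$ is an integer with $|n|\le\rho^2q_j<\rho2^b$. Also $p_j\varepsilon'-p_{j-1}\varepsilon\equiv\pm v\pmod1$, so $\|n\alpha\mp v\|\le\rho^2/q_j<\rho2^{-b}$. This contradicts \eqref{Gb}, applied to $\pm n$.

By Markov's inequality, with probability $1-O(\rho)$ condition \eqref{Gb} holds for at least half of the values of $b$. One index $j$ arises from $O(\log(1/\rho))$ values of $b$. So in this event there are at least $T=\lceil\rho\ell\rceil$ active indices with $\rho2^{b_-}<q_j<2^{b_+}/\rho$, where $b_-$ and $b_+$ are the extreme values of $b$.

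Let $j_1<j_2<\cdots$ be all the active indices with $q_j>\rho2^{b_-}$. They are stopping times for the sequence of partial quotients. If $j$ is active, then one of the values $a_{j+1}\in\{1,2\}$ gives $\|q_{j+1}v\|\ge\rho^2/6$, because
\[
q_j=(2q_j+q_{j-1})-(q_j+q_{j-1}),\qquad q_{j-1}=2(q_j+q_{j-1})-(2q_j+q_{j-1}).
\]
Call $j$ \emph{successful} if $a_{j+1}$ takes such a value and $a_{j+2}\ge2A|v|$. Under Lebesgue measure, given $a_1,\dots,a_j$, this has probability at least $c/A$ for some $c\gg1$.

Since $j_{i+2}\ge j_i+2$, we may condition successively at $j_1,j_3,j_5,\dots$. Given $a_1,\dots,a_{j_1}$, the probability that $j_T$ exists and none of $j_1,\dots,j_T$ is successful is at most $(1-c/A)^{T/2}$. This is $O(\rho)$ by \eqref{Asize}. The intervals on which we conditioned are disjoint and shorter than $1/P$, so the bound $O(\rho)$ also holds under $\PP_\Omega$.

Let $j$ be the first successful index and put $(p,q)=(p_{j+1},q_{j+1})$. As $q\ge P$ depends only on $\alpha$, we have $\|q\beta\|\ge\rho$ with probability $1-O(\rho)$. Then $\|q\beta\|\,\|qv\|\ge\rho^4$. Choose $b$ with $2^{b-1}<q|v|\le2^b$. It lies within $O(\log L)$ of the range \eqref{range}. For $\bs=\bs(b,A)$, the primitive dual vector $\xi(p,q)$ satisfies $\frac12<|\xi(p,q)|_\bs\le1$. A linearly independent dual vector with $|\xi|_\bs\le1$ would force the covolume $|v|$ of the dual lattice to be at most $2/A$, which is false. So (b) holds in this case too.
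\end{proof}

\subsection{Main Lemma and conclusion of the proof}\label{main}

\begin{lem}\label{mainlem}
There is $\kappa>0$, depending only on $d$, with the following property. Let $B>0$ and let $\omega=|t|L^d$ be large. Then, for every cube $\Omega$ of side $2^{-L/(8d)}$,
\[
\PP_\Omega\big[U(\br_L)>\omega^{-B}\big]\ll\omega^{-\kappa}.
\]
\end{lem}

\begin{proof}
Note that $\omega\le\pi L^d$, so $L$ is large. Let $h$ be the largest integer with $(2d+1)^h\le\omega^{1/(2d)}$, and put $\ell=\lfloor L(2d+1)^{-h}\rfloor$. Then
\[
\ell\ge\sqrt L/4,\qquad|t|\ell^d\ge2^{-d}\omega^{1/2},\qquad(3/2)^h\asymp\omega^\gamma,\quad\text{where }\gamma=\frac{\log(3/2)}{2d\log(2d+1)}.
\]
Put $\kappa=\gamma/(2(d+4)(6d+11))$ and $\rho=\omega^{-\kappa}$. Then $|t|\ell^d\ge\rho^{-2}$ and $R^{-6d-11}\gg\omega^{-\gamma/2}$.

We build a binary tree of shapes of depth $h$. Its root is any shape below $\br_L$ of volume $2^{(2d+1)^h\ell}$. An inner node $\br$ of volume $2^{(2d+1)\ell'}$ has as children the shapes $\br'$ and $\br''$ of Lemma \ref{two} with $H=4^{\ell'}$. Both have volume $2^{\ell'}$, so the leaves have volume $2^\ell$. The root has weight $1$. The child $\br'$ receives half the weight of its parent, and $\br''$ receives the full weight. The total weight at depth $i$ is $(3/2)^i$.

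The atoms with a given label $S$ form a coset of $\Lambda$. So in Lemma \ref{two} we may take
\[
K=2^{d+1}\,\#\Big(\Lambda\cap\prod_i[-r_i'',r_i'']\Big).
\]
By Proposition \ref{first}, the error term $8dK/H$ has mean $O(2^{-\ell'})=O(2^{-\ell})$. There are fewer than $2^h\le L$ inner nodes. Hence, with probability $1-O(\rho)$, all the error terms are at most $2^{-\ell/2}$.

By Lemma \ref{leaf} and Markov's inequality, with probability $1-O(\rho)$ the leaves satisfying $U\le1-R^{-6d-11}$ carry at least half of the total weight $(3/2)^h$.

Suppose that both events occur and that $U(\br_L)>\omega^{-B}$. By Proposition \ref{basic}(i), $U>\omega^{-B}$ at every node. Lemma \ref{two} therefore shows that $G=-\log U$ satisfies
\[
G(\br)\ge\tfrac12G(\br')+G(\br'')-2\omega^B2^{-\ell/2}
\]
at every inner node. The last term is smaller than any fixed power of $1/L$. Summing over the tree, we obtain
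\[
B\log\omega\ \ge\ G(\text{root})\ \ge\ \tfrac12(3/2)^hR^{-6d-11}-1\ \gg\ \omega^{\gamma/2}.
\]
This is impossible for large $\omega$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
We may assume that $\omega=|t|(\log N)^d$ is large. To make the exceptional set smaller, we apply Lemma \ref{mainlem} at $T=\lceil B/\kappa\rceil$ scales. Put
\[
L_{j+1}=8d(2d+4)L_j,\qquad P_j=2^{L_j/(8d)},
\]
where $L_1$ is the largest multiple of $8d$ for which $P_{T+1}\le N$. Then $\omega_j=|t|L_j^d\asymp\omega$ for $j\le T$. Let $B'=2^{d+1}B$.

Let $\mathcal E_j\subseteq\T^{2d}$ be the union of the dyadic cubes of side $1/P_{j+1}=2^{-(2d+4)L_j}$ that contain a point with $U(\br_{L_j})>2\omega_j^{-B'}$. By Proposition \ref{basic}(iii), $U(\br_{L_j})$ varies by $O(2^{-L_j})$ on such a cube. So it exceeds $\omega_j^{-B'}$ throughout $\mathcal E_j$. By Lemma \ref{mainlem}, $\mathcal E_j$ has relative measure $O(\omega^{-\kappa})$ in every dyadic cube of side $1/P_j$.

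The set $\mathcal E_1\cap\dots\cap\mathcal E_{j-1}$ is a union of dyadic cubes of side $1/P_j$. By induction, $\mathcal E=\mathcal E_1\cap\dots\cap\mathcal E_T$ has measure $O(\omega^{-\kappa T})=O(\omega^{-B})$.

The set $\mathcal E$ is a disjoint union of cubes of side at least $1/N$. For each of them, the set of $\alpha$ such that $(\alpha,-N\alpha)$ lies in the cube has measure at most $3^d$ times the volume of the cube. Hence $(\alpha,-N\alpha)\in\mathcal E$ only for a set of $\alpha$ of measure $O(\omega^{-B})$. For every other $\alpha$, Proposition \ref{basic}(ii) gives, for some $j\le T$,
\[
\Big|\int e^{itZ_N}\dd x\Big|\le\big(2\omega_j^{-B'}\big)^{1/2^{d+1}}\ll\omega^{-B}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
Let $\Phi_N(t)=\E e^{itD_N}$. Since $Z_N$ is an integer, Theorem \ref{T3}, applied conditionally on $V$, gives
\begin{equation}\label{dom}
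|\Phi_N(2\pi h+s/a_N)|\ll(1+|s|)^{-2}\qquad(h\in\Z,\ |s|\le\pi a_N).
\end{equation}
By The
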